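\documentclass[leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^3}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title[Compressible flow with constant kinematic viscosity]{Global well-posedness of three-dimensional periodic compressible flow with constant kinematic viscosity up to the diatomic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q35; Secondary: 76N10, 35B65}
\keywords{compressible Navier--Stokes equations, large data, global well-posedness, adjoint method, interaction Morawetz estimate}

\begin{document}

\begin{abstract}
We consider the isentropic compressible Navier--Stokes equations with viscous force $\nu\rho\Delta u$ on the three-dimensional torus. For adiabatic exponents $1<\gamma\le 7/5$, a range that includes air, all smooth initial data give rise to a unique global smooth solution. No smallness, symmetry, or irrotationality is assumed. The pressure is treated as a force acting on the viscous Burgers system, and its effect is measured through the adjoint equation. The main tool is an interaction Morawetz estimate for this adjoint equation.
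\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the global regularity of large solutions of the compressible Navier--Stokes equations with constant kinematic viscosity,
\begin{equation}\label{NS}
\rho_t+\dv(\rho u)=0,\qquad \rho\,(u_t+u\cdot\nabla u)+\nabla p=\nu\rho\,\Delta u,\qquad p=p_0\rho^\gamma .
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$. The constant $\nu>0$ is the kinematic viscosity, $p_0>0$, and $\gamma>1$ is the adiabatic exponent.

System \eqref{NS} arises when a Laplacian is added to the velocity equation of gas dynamics. This is a common way to model dissipation, notably in shallow water theory. The mechanical energy of \eqref{NS} need not decrease; see the discussion in \cite{Gent}. Indeed, periodic solutions satisfy
\[
\frac{d}{dt}\int\Big(\frac12\rho|u|^2+\frac{p}{\gamma-1}\Big)=-\nu\int\rho|\nabla u|^2-\frac\nu2\int\nabla\rho\cdot\nabla|u|^2,
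\]
and the last term has no sign. Orenga \cite{Orenga} constructed global weak solutions of the two-dimensional shallow water version under a smallness condition. For the local theory of shallow water systems with degenerate viscosities, see \cite{LPZ}.

More is known when the viscous force is in divergence form. With constant dynamic viscosities, small data lead to global smooth solutions \cite{MN}, and large data lead to global weak solutions if $\gamma>3/2$ \cite{Lions,FNP}. Smooth three-dimensional solutions can implode \cite{MRRS}. Large smooth solutions exist globally in two dimensions if the bulk viscosity grows fast enough with the density \cite{VK}. For degenerate viscosities, including those proportional to the density, large global solutions were recently obtained under rotational symmetry \cite{HMZ,CZZ,HLM}. These results leave open whether large three-dimensional solutions of \eqref{NS} without symmetry stay smooth.

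We prove that they do on the torus whenever $1<\gamma\le7/5$; see Theorem~\ref{thm:global}. Since $\gamma=1+2/f$ for molecules with $f$ degrees of freedom, this covers diatomic and polyatomic gases. The proof does not reach $\gamma>7/5$.

Without pressure, the velocity solves the viscous Burgers system, whose global regularity follows from the maximum principle \cite{KL,PR}. The pressure destroys this principle. Conservation of mass only bounds the enthalpy in $L^{5/2}$, which is too little to bound the velocity even for the linear heat equation. We estimate the defect in the maximum principle by Evans' adjoint method \cite{Evans}. This requires showing that the adjoint density cannot stay concentrated for long, which we do with a two-point functional modeled on the interaction Morawetz estimate of Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}. The density is then bounded in terms of the velocity through a localized form of the effective viscous flux identity \cite{Hoff,Lions,VK}.

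The paper is arranged as follows. Section~\ref{sec:setting} formulates the problem and collects standard estimates. Section~\ref{sec:adjoint} treats the adjoint equation. Local well-posedness and a continuation criterion are shown in Section~\ref{sec:local}, and global well-posedness in Section~\ref{sec:global}.

\section{Problem setting}\label{sec:setting}

\subsection{The initial value problem}
After rescaling space and time, we may assume that $\nu=1$ and that the periodic cube is $\T=(\R/\mathbb Z)^3$. Let $\beta=\gamma-1$. In terms of the enthalpy $h=\gamma p_0\rho^{\beta}/\beta$, the problem reads
\begin{equation}\label{IVP}
\begin{cases}
h_t+u\cdot\nabla h+\beta h\dv u=0 &\text{in }(0,T)\times\T,\\
u_t+u\cdot\nabla u+\nabla h=\Delta u &\text{in }(0,T)\times\T,\\
(h,u)=(h_0,u_0) &\text{at }t=0 .
\end{cases}
\end{equation}
For positive densities this is equivalent to \eqref{NS}. We only assume $h_0\ge0$.

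Integration along particle paths shows that smooth solutions preserve both $h\ge0$ and $h>0$. If $0<\beta\le2/5$, then $h^{1/\beta}$ is a $C^1$ solution of the continuity equation. Since $1/\beta\ge5/2$, we obtain
\begin{equation}\label{mass}
\|h(t)\|_{5/2}\le \|h(t)\|_{1/\beta}=\|h_0\|_{1/\beta}.
\end{equation}

\subsection{Notation}
We write $\|\cdot\|_q$ for the norm of $L^q(\T)$. Spatial integrals without a domain are taken over $\T$, and $B_r$ denotes a ball of radius $r$ in $\R^3$. The letters $c$ and $C$ denote positive constants that may change from line to line. Their dependence is specified where they are used.

\subsection{Theoretical preliminaries}
We use Moser's product inequality \cite[Ch.~13, \S3]{Taylor}
\begin{equation}\label{Moser}
\|\partial^{\alpha}f\,\partial^{\alpha'}g\|_2\le C_k\big(\|f\|_\infty\|g\|_{H^k}+\|g\|_\infty\|f\|_{H^k}\big),\qquad |\alpha|+|\alpha'|\le k,
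\end{equation}
and, for a ball $B\subset\R^3$ centered at $x$, the potential estimate \cite[Lemma 7.16]{GT}
\begin{equation}\label{potential}
\Big|f(x)-\frac1{|B|}\int_B f\Big|\le C\int_B\frac{|\nabla f(y)|}{|x-y|^2}\,dy .
\end{equation}

We also need two consequences of linear parabolic theory \cite[Ch.~IV]{LSU}. Let $z(t)=\int_0^te^{(t-s)\Delta}\nabla f(s)\,ds$ on $[0,2]\times\R^3$. Maximal regularity and the heat kernel bounds give
\begin{equation}\label{par1}
\|\nabla z\|_{L^{10}((0,2)\times\R^3)}+\sup_t\|z(t)\|_{C^{1/4}(\R^3)}\le C\sup_t\|f(t)\|_{L^{10}(\R^3)} .
\end{equation}
Next, let $v$ be a smooth solution of $v_t-\Delta v+b\cdot\nabla v=f$ in $Q=(0,2]\times B_2$, where $|b|\le1$. The interior $W^{2,1}_{10}$ estimate and the parabolic Sobolev embedding give, on the concentric unit ball,
\begin{equation}\label{par2}
\|\nabla v\|_{L^\infty([1,2]\times B_1)}\le C\big(\|v\|_{L^\infty(Q)}+\|f\|_{L^{10}(Q)}\big).
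\end{equation}
The constants in \eqref{potential}--\eqref{par2} are absolute.

Finally, we recall the singular Gronwall inequality \cite[\S7.1]{Henry}. Suppose that $y\ge0$ is continuous on $[0,T)$ with $T<\infty$, that $Y\ge 0$ is nondecreasing, and that $y(t)\le Y(t)+C_1\int_0^t(t-s)^{-1/2}y(s)\,ds$. Then $y\le C(C_1,T)\,Y$.

\section{Results for the adjoint equation}\label{sec:adjoint}

In this section the enthalpy is a given function and time runs backwards. Let $M\ge1$, $H\ge0$, and $0<\tau\le1$. We assume that $w$ and $h$ are smooth on $[0,\tau]\times\T$ and satisfy
\begin{equation}\label{backward}
\mathcal Lw=-\nabla h,\qquad |w|\le M,\qquad \sup_{s}\|h(s)\|_{5/2}\le H,\qquad\text{where }\ \mathcal L=\partial_s+w\cdot\nabla+\Delta .
\end{equation}
Let $m$ solve the adjoint equation
\begin{equation}\label{adjoint}
m_s+\dv(wm)=\Delta m,
\end{equation}
where $m(0)$ is a smooth positive probability density. Then $m(s)$ is a smooth positive probability density for all $s$, and every smooth $f$ satisfies
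\begin{equation}\label{duality}
\frac{d}{ds}\int fm=\int m\,\mathcal Lf .
\end{equation}
Our aim is to bound the first of the two quantities
\[
\mathcal S=\int_0^\tau\|\nabla m\|_{5/3}\,ds,\qquad \mathcal Q=\int_0^\tau\|m\|_5\,ds .
\]
They control the terms containing $h$, because H\"older's inequality gives
\begin{equation}\label{hterms}
\int_0^\tau\!\!\int|h||\nabla m|\le H\mathcal S,\qquad \int_0^\tau\!\!\int h^2m\le H^2\mathcal Q .
\end{equation}
Throughout this section, constants depend at most on $H$.

\subsection{An interaction estimate}
We first estimate the mass of those pairs of points that are close in both position and velocity.

\begin{proposition}\label{prop:interaction}
Assume \eqref{backward} and \eqref{adjoint}. Let $0<L\le1/8$ and $\theta(\zeta)=(1+L^2|\zeta|^2)^{-1}$. Then
\[
\mathcal I:=\frac1{L^3}\int_0^\tau\!\!\iint_{|x-y|<L}\theta\big(w(x)-w(y)\big)\,m(x)m(y)\,dx\,dy\,ds
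\le C\big(M^{10/9}+L^{-2}+M^{1/9}\mathcal S+\mathcal Q\big).
\]
\end{proposition}

\begin{proof}
\textbf{The two-point identity.} We write
\[
z=x-y,\qquad \zeta=w(x)-w(y),\qquad A_{ij}=\partial_jw_i(x),\qquad B_{ij}=\partial_jw_i(y),
\]
and $\langle F\rangle=\iint F\,m(x)m(y)\,dx\,dy$. Let $\Psi(z,\zeta)$ be smooth and periodic in $z$. Applying \eqref{duality} in both variables and using the chain rule, we find
\begin{equation}\label{twopoint}
\frac{d}{ds}\langle\Psi\rangle=\langle J\rangle-\big\langle\nabla_\zeta\Psi\cdot(\nabla h(x)-\nabla h(y))\big\rangle,
\end{equation}
where, with summation over repeated indices,
\[
J=(\zeta\cdot\nabla_z+2\Delta_z)\Psi+2\Psi_{\zeta_iz_j}(A_{ij}+B_{ij})+\Psi_{\zeta_i\zeta_k}(A_{ij}A_{kj}+B_{ij}B_{kj}).
\]

\smallskip\noindent\textbf{Choice of $\Psi$.} For $z\in[-\frac12,\frac12]^3$ let $d=(L^2+|z|^2)^{1/2}$, so that $L\le d\le1$. Fix $\chi\in C_c^\infty(\{|z|<1/2\})$ with $\chi=1$ for $|z|\le1/4$. Let $a$ be the periodic extension of $\chi\,(d+d^{10/9})$. It satisfies $|\nabla^ja|\le Cd^{1-j}$ for $1\le j\le4$. We take
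\[
\Psi=\Psi_0+K\Phi,\qquad \Psi_0=\theta(\zeta)\big(\zeta\cdot\nabla a(z)-2\Delta a(z)\big),\qquad \Phi=(1+|\zeta|^2)^{5/9},
\]
where the absolute constant $K$ is fixed below. We also introduce the weights
\[
\mu=(1+|\zeta|^2)^{-4/9},\qquad P=\theta\,d^{-26/9}\big(1+d^2|\zeta|^2\big).
\]

\smallskip\noindent\textbf{The terms without velocity gradients.} The third derivatives of $a$ cancel, and
\[
(\zeta\cdot\nabla_z+2\Delta_z)\Psi=\theta\,\big(\zeta\cdot\nabla^2a\,\zeta-4\Delta^2a\big).
\]
For $1\le k<2$ we have $\nabla^2d^k\ge k(k-1)d^{k-2}I$. Applying the formula $\Delta d^k=k(k+1)d^{k-2}-k(k-2)L^2d^{k-4}$, which holds for all real $k$, twice gives
\[
-\Delta^2d^k=k(2-k)\Big[(k^2-1)d^{k-4}+2(k-1)(4-k)L^2d^{k-6}+(4-k)(6-k)L^4d^{k-8}\Big].
\]
In particular, $-\Delta^2d=15L^4d^{-7}$ and $-\Delta^2d^{10/9}\ge c\,d^{-26/9}$. We use these facts for $|z|\le1/4$. For $|z|\ge1/4$, both $P$ and $|(\zeta\cdot\nabla_z+2\Delta_z)\Psi|$ are at most $C\theta(1+|\zeta|^2)\le CL^{-2}$. Hence there is an absolute constant $c_0>0$ such that, everywhere,
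\begin{equation}\label{good}
(\zeta\cdot\nabla_z+2\Delta_z)\Psi\ge c_0P+c_0L^{-3}\theta\,\mathbf 1_{\{|z|<L\}}-CL^{-2}.
\end{equation}

\smallskip\noindent\textbf{The terms with velocity gradients.} We have $|\nabla^j\theta|\le C\theta\,(L^{-1}+|\zeta|)^{-j}$ for $j\le 2$. Together with the bounds on $a$ and $d\ge L$, this yields
\begin{equation}\label{psi0}
|\Psi_0|\le \frac CL,\qquad |\nabla_\zeta\Psi_0|\le C,\qquad |\nabla_\zeta^2\Psi_0|\le\frac{C}{L^{-1}+|\zeta|}\le C\mu,\qquad |\nabla_z\nabla_\zeta\Psi_0|\le \frac{C\theta}{d}.
\end{equation}
Since $d\le1$, we have $(d^2+d^2|\zeta|^2)^{4/9}\le1+d^2|\zeta|^2$. With $\theta\le1$, this gives $\theta^2d^{-2}\le P\mu$. Therefore
\begin{equation}\label{mixed}
|\nabla_z\nabla_\zeta\Psi|\le C\sqrt{P\mu},
\end{equation}
where $C$ does not depend on $K$. Moreover, $\frac{10}{81}\mu I\le\nabla^2\Phi\le\frac{10}9\mu I$. By \eqref{good}--\eqref{mixed} and Young's inequality, we can fix $K$ so large that
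\begin{equation}\label{Jlower}
J\ge\frac{c_0}2P+\mu\big(|A|^2+|B|^2\big)+c_0L^{-3}\theta\,\mathbf 1_{\{|z|<L\}}-CL^{-2}.
\end{equation}

\smallskip\noindent\textbf{The pressure terms.} Because $|\zeta|\le2M$, we have $|\nabla_\zeta\Psi|\le CM^{1/9}$. We integrate by parts in $x$. The derivative falls on $m(x)$, on the argument $z$, or on the argument $\zeta$. Using \eqref{mixed}, $|\nabla_\zeta^2\Psi|\le C\mu$, and $\mu\le1$, we obtain
\begin{align*}
\big|\langle\nabla_\zeta\Psi\cdot\nabla h(x)\rangle\big|
&\le CM^{1/9}\int|h||\nabla m|+C\Big\langle|h(x)|\big(\sqrt{P\mu}+\mu|A|\big)\Big\rangle\\
&\le CM^{1/9}\int|h||\nabla m|+C\int h^2m+\Big\langle\frac{c_0}4P+\mu|A|^2\Big\rangle .
\end{align*}
The term with $\nabla h(y)$ obeys the same bound with $B$ in place of $A$.

We insert these two bounds and \eqref{Jlower} into \eqref{twopoint} and integrate over $(0,\tau)$. The claim follows from \eqref{hterms} and $|\Psi|\le C(L^{-1}+M^{10/9})$.
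\end{proof}

\subsection{A gradient bound for the adjoint density}
The next estimate is linear in $M$, and its constant is small on a time interval that does not depend on $M$.

\begin{proposition}\label{prop:gradient}
There are $\tau_0\in(0,1]$ and $C_H>0$, depending only on $H$, with the following property. If \eqref{backward} and \eqref{adjoint} hold with $\tau\le\tau_0$ and $\|m(0)\|_{5/3}\le M^{14/9}$, then
\[
\int_0^\tau\|\nabla m\|_{5/3}\,ds\le C_H\,\tau^{1/6}M .
\]
\end{proposition}

\begin{proof}
We set
\[
N=\|m\|_{5/3},\qquad D=N^{-2/3}\|m^{5/6}\|_{H^1}^2,\qquad G=\int m|\nabla w|^2,
\]
and denote their integrals over $(0,\tau)$ by $\mathcal N$, $\mathcal D$, and $\mathcal G$. These are finite because all functions are smooth.

\smallskip\noindent\textbf{Interpolation.} From $\nabla m=\frac65m^{1/6}\nabla m^{5/6}$ and H\"older's inequality with $\frac35=\frac1{10}+\frac12$, we get $\|\nabla m\|_{5/3}\le CN^{1/2}D^{1/2}$. The embedding $H^1\hookrightarrow L^6$ gives $\|m\|_5=\|m^{5/6}\|_6^{6/5}\le CN^{2/5}D^{3/5}$. Thus
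\begin{equation}\label{SQ}
\mathcal S\le C\mathcal N^{1/2}\mathcal D^{1/2},\qquad \mathcal Q\le C\mathcal N^{2/5}\mathcal D^{3/5},
\end{equation}
and
\begin{equation}\label{m73}
\int m^{7/3}\le N^{4/3}\|m\|_5\le CN^{26/15}D^{3/5}.
\end{equation}

\smallskip\noindent\textbf{Testing with $|w|^2$.} We have $\mathcal L|w|^2=2|\nabla w|^2-2w\cdot\nabla h$. By \eqref{duality} and an integration by parts,
\[
2\mathcal G\le M^2-2\int_0^\tau\!\!\int h\,(m\dv w+w\cdot\nabla m).
\]
Young's inequality and \eqref{hterms} yield
\begin{equation}\label{Gbound}
\mathcal G\le C\big(M^2+M\mathcal S+\mathcal Q\big).
\end{equation}

\smallskip\noindent\textbf{Testing with $m^{2/3}$.} Equation \eqref{adjoint} gives
\[
\frac{d}{ds}N^{5/3}+\frac85\|\nabla m^{5/6}\|_2^2=-\frac23\int m^{5/3}\dv w\le CG^{1/2}\Big(\int m^{7/3}\Big)^{1/2}.
\]
Dividing by $N^{2/3}$ and using \eqref{m73}, we find $\frac53N'+\frac85D\le\frac85N+CG^{1/2}N^{1/5}D^{3/10}$. We integrate in time and apply H\"older's inequality to get
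\begin{equation}\label{Dbound}
\mathcal D\le C\big(M^{14/9}+\mathcal N+\mathcal G^{1/2}\mathcal N^{1/5}\mathcal D^{3/10}\big).
\end{equation}

\smallskip\noindent\textbf{Use of the interaction estimate.} Let $L$, $\theta$, and $\mathcal I$ be as in Proposition~\ref{prop:interaction}. For fixed $s$ and $x$, put $f(y)=\theta(w(x)-w(y))\,m(y)$. Let $\widetilde m(x)$ be the mean of $f$ over the ball of radius $L$ centered at $x$. We have $f(x)=m(x)$ and $|\nabla f|\le|\nabla m|+CLm|\nabla w|$. By \eqref{potential},
\[
m\le\widetilde m+r,\qquad r=C\,\frac{\mathbf 1_{\{|\cdot|<L\}}}{|\cdot|^2}*\big(|\nabla m|+Lm|\nabla w|\big).
\]
The convolution kernel has integral $4\pi L$, and $\|m\nabla w\|_{5/3}\le G^{1/2}\|m\|_5^{1/2}$. Hence
\[
\|r\|_{5/3}\le CL\|\nabla m\|_{5/3}+CL^2G^{1/2}\|m\|_5^{1/2}.
\]
The function $m_1=(m-r)_+$ is bounded by both $m$ and $\widetilde m$, so
\[
\|m_1\|_{5/3}\le\|m_1\|_1^{1/5}\|m_1\|_2^{4/5}\le\Big(\int m\widetilde m\Big)^{2/5}.
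\]
Since $m\le m_1+r$ and $\int_0^\tau\!\int m\widetilde m\le\mathcal I$, we arrive at
\begin{equation}\label{Nbound}
\mathcal N\le \tau^{3/5}\mathcal I^{2/5}+CL\mathcal S+CL^2\mathcal G^{1/2}\mathcal Q^{1/2}.
\end{equation}

\smallskip\noindent\textbf{Closing the estimates.} We choose $L=\frac18\tau^{1/3}M^{-5/9}$ and normalize by setting
\[
n=M^{-4/9}\mathcal N,\qquad Z=1+n+M^{-14/9}\mathcal D+M^{-2}\mathcal G .
\]
Then \eqref{SQ} gives
\begin{equation}\label{SQ2}
\mathcal S\le CMn^{1/2}Z^{1/2}\le CMZ,\qquad \mathcal Q\le CM^{10/9}n^{2/5}Z^{3/5}\le CM^{10/9}Z .
\end{equation}
By Proposition~\ref{prop:interaction}, $\mathcal I\le C\tau^{-2/3}M^{10/9}Z$. Since $Z\ge1$ and $\tau\le 1$, each term on the right of \eqref{Nbound} is at most $C\tau^{1/3}M^{4/9}Z$. Therefore
\begin{equation}\label{nsmall}
n\le C\tau^{1/3}Z .
\end{equation}
Now \eqref{Dbound}, \eqref{Gbound}, \eqref{SQ2}, and \eqref{nsmall} imply
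\begin{align*}
M^{-14/9}\mathcal D&\le C\big(1+n+n^{1/5}Z^{4/5}\big)\le C\big(1+\tau^{1/15}Z\big),\\
M^{-2}\mathcal G&\le C\big(1+n^{1/2}Z^{1/2}+n^{2/5}Z^{3/5}\big)\le C\big(1+\tau^{2/15}Z\big).
\end{align*}
Altogether $Z\le C+C\tau^{1/15}Z$, so $Z\le C$ if $\tau_0$ is small enough. Then $n\le C\tau^{1/3}$, and the first bound in \eqref{SQ2} proves the claim.
\end{proof}

\section{Local well-posedness}\label{sec:local}

We return to \eqref{IVP}. The viscous term absorbs the coupling between $h$ and $u$, so the sound speed needs no positive lower bound. Strong damping is used in the same way for an acoustic wave equation in \cite[Section 3]{FNW}. The continuation criterion follows from a logarithmic estimate of Beale--Kato--Majda type \cite{BKM}.

\begin{theorem}[Local well-posedness]\label{thm:local}
Let $\beta>0$, and let $h_0$ and $u_0$ be smooth on $\T$. Then \eqref{IVP} has a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then
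\[
\sup_{t<T^*}\big(\|u(t)\|_\infty+\|h(t)\|_\infty\big)=\infty .
\]
\end{theorem}

\begin{proof}
\textbf{Energy estimates.} Let $k\ge3$ and $E_k=\|h\|_{H^k}^2+\|u\|_{H^k}^2$. For $|\alpha|\le k$, we apply $\partial^\alpha$ to both equations and test with $\partial^\alpha h$ and $\partial^\alpha u$.

The expressions $[\partial^\alpha,u\cdot\nabla]h$ and $\partial^\alpha(h\dv u)$ are sums of products of a derivative of $\nabla u$ and a derivative of $h$, of total order $|\alpha|$. By \eqref{Moser}, their $L^2$ norms are at most
\[
C_k\big(\|\nabla u\|_\infty\|h\|_{H^k}+\|h\|_\infty\|\nabla u\|_{H^k}\big).
\]
Likewise, $\|[\partial^\alpha,u\cdot\nabla]u\|_2\le C_k\|\nabla u\|_\infty\|u\|_{H^k}$. We integrate the transport and pressure terms by parts. Young's inequality then gives
\begin{equation}\label{energy}
\frac{d}{dt}E_k+\|\nabla u\|_{H^k}^2\le C_{k,\beta}\big(1+\|\nabla u\|_\infty+\|h\|_\infty^2\big)E_k .
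\end{equation}

\smallskip\noindent\textbf{Existence and uniqueness.} Estimate \eqref{energy} also holds for the Fourier--Galerkin approximations of \eqref{IVP}. Since $H^3\hookrightarrow W^{1,\infty}$, it bounds $E_3$ on a time interval whose length depends only on $\beta$ and an upper bound for $E_3(0)$. It then bounds every $E_k$ on the same interval. The equations bound the time derivatives, and compactness yields a smooth solution. Uniqueness follows from the $L^2$ estimate for the difference of two smooth solutions. The solution can be continued as long as $E_3$ stays bounded.

\smallskip\noindent\textbf{Continuation.} Suppose that $T^*<\infty$ and that $u$ and $h$ are bounded. Constants may now depend on these bounds, on $T^*$, on $\beta$, and on the data. Let $Y(t)=e+\sup_{[0,t]}E_3$. Duhamel's formula gives
\[
\|\nabla u(t)\|_\infty\le C+C\int_0^t\frac{\|\nabla u(s)\|_\infty}{\sqrt{t-s}}\,ds+C\int_0^t\min\Big\{\frac{\|h(s)\|_\infty}{t-s},\frac{\|\nabla h(s)\|_\infty}{\sqrt{t-s}}\Big\}\,ds .
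\]
Splitting the last integral at $t-s=1/Y(t)$ bounds it by $C\log Y(t)$. The singular Gronwall inequality yields $\|\nabla u\|_\infty\le C\log Y$. By \eqref{energy}, $Y(t)\le Y(0)+C\int_0^tY\log Y\,ds$. Hence $Y$ is bounded on $[0,T^*)$, which contradicts the maximality of $T^*$.
\end{proof}

\section{Global well-posedness}\label{sec:global}

From now on $0<\beta\le2/5$ and $h_0\ge0$. We let $(h,u)$ be the solution from Theorem~\ref{thm:local} and set $H=\|h_0\|_{1/\beta}$.

\subsection{Estimates at the viscous scale}
A velocity of size $M$ determines the length scale $M^{-1}$ and the time scale $M^{-2}$. On these scales the velocity is H\"older continuous, and a bound on the enthalpy improves itself.

\begin{proposition}\label{prop:density}
There are constants $\Lambda=\Lambda(\beta)$ and $M_*=M_*(\beta,H)$, and an absolute constant $C_*$, with the following property. Let $M\ge M_*$ and $2M^{-2}\le t_1<T^*$, and assume that
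\[
|u|\le M,\qquad h\le\Lambda M^2\qquad\text{on }[t_1-2M^{-2},t_1]\times\T .
\]
Then, for all $x$ and $y$,
\begin{equation}\label{viscous}
h(t_1,x)\le\tfrac12\Lambda M^2,\qquad |u(t_1,x)-u(t_1,y)|\le C_*M\big(M|x-y|\big)^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Rescaling.} We replace $(h,u)$ by $(M^{-2}h,M^{-1}u)$ evaluated at $(t_1+(t-2)M^{-2},\,x/M)$. The new functions solve the same equations on $[0,2]\times\R^3$, have period $M$, and satisfy $|u|\le1$ and $0\le h\le\Lambda$. By \eqref{mass},
\[
\int_{[0,M]^3}h^{10}\,dx\le\Lambda^{15/2}H^{5/2}M^{-2}.
\]
Once $\Lambda$ has been chosen, we take $M_*\ge8$ so large that the right-hand side is at most $1$. Then $\|h(t)\|_{L^{10}(B_3)}\le1$ for every ball of radius $3$. The rest of the proof uses no other upper bound on $h$, so the constants $C$ and $C_1$ below are absolute.

\smallskip\noindent\textbf{Regularity of the velocity.} Fix concentric balls $B_1\subset B_2\subset B_3$ and a cutoff $0\le\chi\le 1$ in $C_c^\infty(B_3)$ that equals $1$ on $B_2$. Let $z$ solve $z_t-\Delta z=-\nabla(\chi h)$ with $z(0)=0$. It is controlled by \eqref{par1}. The function $v=u-z$ is therefore bounded, and in $B_2$ it solves
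\[
v_t-\Delta v+u\cdot\nabla v=-u\cdot\nabla z .
\]
We apply \eqref{par2} to $v$. Since the center of the balls is arbitrary and $|u|\le 1$, we obtain
\begin{equation}\label{ureg}
\sup_{B_1}\|\nabla u\|_{L^{10}((1,2)\times B_1)}+\sup_{1\le t\le2}\|u(t)\|_{C^{1/4}(\R^3)}\le C .
\end{equation}
Scaling back gives the second inequality in \eqref{viscous}.

\smallskip\noindent\textbf{Bound on the enthalpy.} Let $R=(1-\Delta)^{-1}$, which is convolution with $\Gamma(x)=e^{-|x|}/(4\pi|x|)$, and let $\phi=-R\dv u$. By \eqref{ureg} and the Schauder estimate for $R$, we have $|\phi|+|\nabla\phi|\le C$ for $1\le t\le2$. The local $L^{10}$ bound on $h$ gives $|Rh|\le C$. We apply $-R\dv$ to the velocity equation and use $-R\Delta=1-R$. The result is
\begin{equation}\label{flux}
\dv u=h+(\partial_t+u\cdot\nabla)\phi-g,\qquad g=\phi+u\cdot\nabla\phi+Rh+R\dv(u\cdot\nabla u).
\end{equation}

Let $X(t)$, $1\le t\le2$, be a particle path. It stays in a fixed unit ball. We have $|R\dv(u\cdot\nabla u)|\le|\nabla\Gamma|*|\nabla u|$, and $\nabla\Gamma$ is locally in $L^{10/9}$ and decays exponentially. Covering $\R^3$ by unit balls and using \eqref{ureg}, we find $\int_1^2|g(t,X(t))|\,dt\le C$. Consequently, the function
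\[
b(t)=\phi(t,X(t))-\int_1^tg(s,X(s))\,ds
\]
satisfies $|b|\le C_1$.

By \eqref{flux} and the first equation in \eqref{IVP}, the function $q(t)=h(t,X(t))\,e^{\beta b(t)}\ge0$ solves
\[
q'=-\beta e^{-\beta b}q^2\le-\beta e^{-\beta C_1}q^2 .
\]
Whatever the value of $q(1)$, this implies $q(2)\le e^{\beta C_1}/\beta$. Hence $h(2,X(2))\le e^{2\beta C_1}/\beta$. Every point is the endpoint of a particle path, so the first inequality in \eqref{viscous} holds with $\Lambda=2e^{2\beta C_1}/\beta$.
\end{proof}

\subsection{The main result}
We can now show that the size of the solution grows by at most a fixed factor in a fixed time.

\begin{theorem}[Global well-posedness]\label{thm:global}
Let $1<\gamma\le7/5$, and let $h_0\ge0$ and $u_0$ be arbitrary smooth data on $\T$. Then \eqref{IVP} has a unique solution $(h,u)\in C^\infty([0,\infty)\times\T)$. It satisfies
\begin{equation}\label{growth}
\|u(t)\|_\infty^2+\|h(t)\|_\infty\le C_0\,e^{\omega t}\qquad\text{for all }t\ge0,
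\end{equation}
where $\omega$ depends only on $H=\|h_0\|_{1/(\gamma-1)}$, and $C_0$ depends on $\gamma$ and the data. In particular, for every $\nu>0$ and all smooth periodic data with $\rho_0>0$, system \eqref{NS} has a unique global smooth solution with positive density.
\end{theorem}

\begin{proof}
\textbf{Choice of the constants.} With $\tau_0$ and $C_H$ from Proposition~\ref{prop:gradient}, choose $\tau_1=\tau_1(H)\in(0,\tau_0]$ such that $HC_H\tau_1^{1/6}\le1/4$.

For $0<\eta\le1\le M$ and $x_1\in\T$, let $m_0$ be the periodic heat kernel centered at $x_1$ at time $(\eta/M)^2$. It is a smooth positive probability density, and there is an absolute constant $C_2$ such that
\begin{equation}\label{kernel}
\|m_0\|_{5/3}\le C_2(M/\eta)^{6/5},\qquad \int\big(M|x-x_1|\big)^{1/4}m_0(x)\,dx\le C_2\eta^{1/4}.
\end{equation}
We fix $\eta$ so that $C_*C_2\eta^{1/4}\le1/4$, and we set $t_*=\min\{1,T^*/2\}$. Since $6/5<14/9$, there is $M_1\ge M_*$ such that $2M^{-2}\le t_*$ and $C_2(M/\eta)^{6/5}\le M^{14/9}$ for all $M\ge M_1$. We introduce the continuous nondecreasing function
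\[
\mathcal M(t)=\max\Big\{M_1,\ \sup_{s\le t}\|u(s)\|_\infty,\ \sup_{s\le t}\big(\|h(s)\|_\infty/\Lambda\big)^{1/2}\Big\}.
\]

\smallskip\noindent\textbf{Growth over one time step.} We claim that
\begin{equation}\label{step}
\mathcal M(t)<4\mathcal M(t_0)\qquad\text{whenever }\ t_*\le t_0\le t\le t_0+\tau_1\ \text{ and }\ t<T^* .
\end{equation}
Suppose not. Let $M=4\mathcal M(t_0)$, and let $t_1\in(t_0,t_0+\tau_1]$ be the first time at which $\mathcal M(t_1)=M$. Proposition~\ref{prop:density} applies and gives $\|h(t_1)\|_\infty\le\frac12\Lambda M^2$. The value $M$ is therefore attained by the velocity: there is a point $x_1$ with $|u(t_1,x_1)|=M$. By \eqref{viscous} and \eqref{kernel},
\begin{equation}\label{lower}
\Big|\int u(t_1)\,m_0\Big|\ge\frac34M .
\end{equation}

Set $\tau=t_1-t_0$. The functions $w(s)=-u(t_1-s)$ and $h(t_1-s)$ satisfy \eqref{backward} on $[0,\tau]$, by \eqref{IVP} and \eqref{mass}. Let $m$ solve \eqref{adjoint} with $m(0)=m_0$. Identity \eqref{duality} gives
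\[
\frac{d}{ds}\int wm=\int h(t_1-s)\,\nabla m .
\]
By \eqref{hterms} and Proposition~\ref{prop:gradient},
\[
\Big|\int u(t_1)\,m_0\Big|\le\|u(t_0)\|_\infty+H\mathcal S\le\frac M4+HC_H\tau_1^{1/6}M\le\frac M2 .
\]
This contradicts \eqref{lower} and proves \eqref{step}.

\smallskip\noindent\textbf{Iteration.} Repeated use of \eqref{step} yields $\mathcal M(t)\le4^{1+t/\tau_1}\mathcal M(t_*)$ for all $t<T^*$. By Theorem~\ref{thm:local}, $T^*=\infty$, and \eqref{growth} holds with $\omega=(2\log4)/\tau_1$. Finally, if $\rho_0$ is smooth and positive, then so is $h_0$. The enthalpy stays positive, and $\rho=(\beta h/(\gamma p_0))^{1/\beta}$ gives the required solution of \eqref{NS}.
\end{proof}

\section{Conclusion}

We have shown that smooth periodic solutions of the three-dimensional isentropic Navier--Stokes equations with constant kinematic viscosity never become singular when $1<\gamma\le7/5$, whatever the size of the data. Conservation of mass is the only conserved quantity used. The missing energy inequality is replaced by an approximate maximum principle for the velocity, which rests on the interaction estimate for the adjoint equation.

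The proof needs the enthalpy to be bounded in $L^{5/2}$, and it uses the Laplacian form of the viscosity. It therefore does not cover monatomic gases, the shallow water exponent $\gamma=2$, or viscous stresses in divergence form.

\end{document}
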